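\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\dbar{\bar\partial}
\def\eps{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Classification of singularities for the Goldstein--Petrich flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which curves can appear at a singular time of a smooth solution of the flow
$$z_t=-z_{xxx}+\frac32\,\bar z_x z_{xx}^2,$$
a local model of vortex patch dynamics and the geometric form of the focusing modified KdV equation. We prove that a planar curve parametrized by arclength is the limit of a smooth solution if and only if none of its subarcs is tree-like, that is, cancels by retracing itself. In particular every locally injective, locally rectifiable curve occurs, whatever its size, its singular set and its behaviour at infinity. The solutions are obtained from a $\dbar$-problem whose data are built from the transfer matrix of the curve.
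\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Goldstein--Petrich flow
\begin{equation}\label{flow}
z_t=-z_{xxx}+\frac32\,\bar z_xz_{xx}^2,\qquad |z_x|=1,
\end{equation}
of curves $z(t,\cdot):\R\to\C$. It was introduced in \cite{GP} as a local approximation to the motion of the boundary of a vortex patch in an ideal planar fluid. In terms of the curvature $k$, defined by $z_{xx}=ikz_x$, the equation reads $z_t=-(k^2/2+ik_x)z_x$, and $k$ solves the focusing modified KdV equation
\begin{equation}\label{mkdv}
k_t+k_{xxx}+\tfrac32k^2k_x=0.
\end{equation}
Since \eqref{flow} is invariant under $(t,x)\mapsto(-t,-x)$, we may approach a singular time from above. We say that a smooth solution on $(0,t_0)\times\R$ \emph{develops} the curve $z_0$ if
\begin{equation}\label{develop}
z(t,\cdot)\to z_0\ \text{ locally uniformly},\qquad z_x(t,\cdot)\to z_0'\ \text{ in }L^1_{\rm loc},\qquad t\to0^+.
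\end{equation}
Given the first condition, the second holds exactly when $|z_0'|=1$ almost everywhere, so that the limit keeps the constraint in \eqref{flow}.

Perelman and Vega \cite{PV} found self-similar solutions that develop the double logarithmic spirals
\begin{equation}\label{spiral}
z_0(x)=x(1+\mu^2)^{-1/2}e^{i(\theta_\pm-\mu\log|x|)},\qquad \pm x>0,
\end{equation}
when $|\mu|+|\theta_+-\theta_-|$ is small; for $\mu=0$ these are corners. Following the numerical study \cite{Hoz}, Dunst and Kokocki \cite{DK} used Painlev\'e II transcendents to obtain every spiral \eqref{spiral} whose two arms are distinct. At the level of \eqref{mkdv}, Correia and C\^ote \cite{CC1,CC2} constructed solutions which behave at $t=0$ like a small self-similar solution plus a subcritical perturbation (see also \cite{CCV}). These results concern a single singular point of critical strength. The curvature of a corner is a Dirac mass, which already lies outside the sharp range $H^s$, $s>-1/2$, of the Cauchy theory for \eqref{mkdv} \cite{HKV}, and we know of no earlier construction for \eqref{flow} with two corners.

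We answer the general question behind these works: \emph{which curves are developed by smooth solutions?} Following \cite{HL,BGLY}, an arc $z_0|_{[x,y]}$, $x<y$, is called \emph{tree-like} if it factors through a continuous closed path in a real tree. The basic example is an arc followed by its own reversal. A curve is \emph{reduced} if it has no tree-like arc.

\begin{theorem}\label{main}
Let $z_0:\R\to\C$ be Lipschitz with $|z_0'|=1$ almost everywhere. The following are equivalent.
\begin{enumerate}
\item[(i)] The curve $z_0$ is reduced.
\item[(ii)] It is developed by a smooth solution of \eqref{flow} on $(0,\infty)\times\R$.
\item[(iii)] It is developed by a smooth solution of \eqref{flow} on $(0,t_0)\times\R$, for some $t_0>0$.
\end{enumerate}
\end{theorem}

Thus the only obstruction is topological. The tangent of $z_0$ is merely measurable, and no assumption is made on $z_0$ or on the solution as $|x|\to\infty$. The theorem covers all polygonal lines that never turn back on themselves, all Lipschitz graphs, and simple curves with dense sets of corners, cusps or spirals. It also accounts for the case excluded in \cite{DK}, where $z_0(-x)=z_0(x)$. By reversibility, the singularity is also formed in forward time and the solution continues through it.

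\begin{corollary}\label{cor}
Let $z_0:\R\to\C$ be a locally injective curve parametrized by arclength. There is a continuous map $z:\R^2\to\C$ with $z(0,\cdot)=z_0$ which is a smooth solution of \eqref{flow} for $t\ne0$. Its curvature satisfies $\int_I|k(t,x)|\,dx\to\infty$ as $t\to0$, for every bounded open interval $I$ such that $z_0'\notin BV(I)$.
\end{corollary}

Let us describe the proof. We prescribe the behaviour of the fundamental solution of the Lax pair for large values of the spectral parameter $\lambda$. Our data play the role of the Stokes multipliers in \cite{DK}, and are built from approximate Weyl solutions of $z_0$. Weyl functions were used as data for KdV in \cite{GR,Kot}. The main difficulty here is that the spectral problem is not self-adjoint. An eigenvalue $\lambda$ corresponds to a breather of size $1/|\lambda|$ and velocity $-4\im\lambda^3/\im\lambda$. A rough curve may have infinitely many eigenvalues near the Stokes ray $\arg\lambda=\pi/3$, and these breathers do not disperse. We cover the ray by thin cells and remove the poles in each cell during a time interval reserved for that cell. At any moment only one cell is active, and it is so small that its effect on the position of the curve tends to zero.

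For the converse we show that, on the time scale $|\lambda|^{-2}$, the growth of eigenfunctions is transported along the curve with a velocity depending on $\arg\lambda$. This is compatible with subharmonicity in $\lambda$ only if the curve is reduced.

The generality has a price. We obtain no rate in \eqref{develop}, no bound at spatial infinity and no uniqueness. In particular we do not recover the uniform $O(t^{1/3})$ estimate or the expansions of \cite{DK} for \eqref{spiral}. The theorem also says nothing about true Euler patches, whose boundaries stay smooth \cite{Ch,BC}. For the related binormal flow, Banica and Vega \cite{BV} constructed smooth solutions developing polygonal lines with corners at the integers, under a summability condition on the angles. Jerrard and Smets \cite{JS} introduced weak binormal flows of rectifiable curves, and the integration by parts in Section~4 is modelled on their formulation. \\[5pt]
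\noindent{\bf Outline.} Section 2 relates reduced curves to the growth of the transfer matrix and sets up the $\dbar$-problem. In Section 3 we construct its data. Section 4 contains the transport property, and in Section 5 we prove Theorem \ref{main} and Corollary \ref{cor}. \\[5pt]
\noindent{\bf Notation.} We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for a two-sided bound; the positive constants $c,C$ may change from line to line. Throughout, $N:=|\lambda|$, $\A_\rho:=\{\rho\le N<2\rho\}$, $\C_+$ is the upper half-plane and $\|\cdot\|$ is the operator norm. We put $f^\sharp(\lambda):=\overline{f(-\bar\lambda)}$, and call a matrix function $f$ \emph{symmetric} if $f^\sharp=f$ and $f(\lambda)f(\bar\lambda)^*=I$. The Cauchy transform $\mathcal Cf(\lambda):=\pi^{-1}\int f(\zeta)(\lambda-\zeta)^{-1}dA(\zeta)$ satisfies $\dbar\mathcal Cf=f$.

\section{Transfer matrices and the $\dbar$-problem}
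Let $\sigma_3=\operatorname{diag}(1,-1)$, $\ell:=-i\lambda$ and
$$
\langle\xi_1+i\xi_2\rangle:=\begin{pmatrix}\xi_1&\xi_2\\ \xi_2&-\xi_1\end{pmatrix},\qquad J:=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
$$
For a smooth family of curves with $|z_x|=1$, the matrix $T:=\langle z_x\rangle$ satisfies $T^2=I$, $TJ=-JT$ and $T_x=kJT$. Write $z_t=(\alpha_1+i\alpha_2)z_x$ and, for a real function $\beta$, put
\begin{equation}\label{lax}
\mathcal A:=\ell T,\qquad \mathcal B:=\ell\langle z_t\rangle+\ell^2\beta J-4\ell^3T.
\end{equation}
Then
\begin{equation}\label{zc}
\mathcal A_t-\mathcal B_x+[\mathcal A,\mathcal B]=-\ell^2(\beta_x+2\alpha_2)J+\ell^3(4k-2\beta)JT.
\end{equation}
Hence, for a solution of \eqref{flow} and $\beta=2k$, the system $\psi_x=\mathcal A\psi$, $\psi_t=\mathcal B\psi$ is compatible. This is the Lax pair of \eqref{mkdv} in the gauge of \cite{ZT}.

The first equation makes sense for any curve $z_0$ parametrized by arclength. Its \emph{transfer matrix} $\Phi(y,x;\lambda)\in SL_2(\C)$ is defined by $\partial_y\Phi=\ell\langle z_0'(y)\rangle\Phi$ and $\Phi(x,x;\lambda)=I$. It is entire and symmetric, and
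\begin{equation}\label{Phi}
\|\Phi(y,x;\lambda)\|\le e^{|y-x||\im\lambda|},\qquad \Phi(y,x;\lambda)=I+\ell\langle z_0(y)-z_0(x)\rangle+O(\lambda^2).
\end{equation}

We use two standard consequences of the Riesz representation theorem and Cartan's lemma (see \cite{AG,Lev}).
\begin{enumerate}
\item[(P1)] If $f\ge0$ is superharmonic in $\C_+$ and $\inf f/\im\lambda=0$, then $R^{-1}f(R\,\cdot)\to0$ in $L^1_{\rm loc}(\C_+)$ as $R\to\infty$.
\item[(P2)] Let $Y$ be a compact subset of a bounded smooth domain $\mathcal O$. If $f\le L$ is subharmonic in $\mathcal O$ and $\sup_Yf\ge-L$, then $\int_{\mathcal O}|f|+\int_Y|\nabla f|+\int_Y\Delta f\le CL$. If $f=\log|a|$ with $a$ holomorphic and $0<\eps<1/2$, then $f\ge-CL\log(1/\eps)$ on $Y$ outside at most $CL$ disks whose radii have sum at most $\eps$. Here $C=C(\mathcal O,Y)$.
\end{enumerate}

Define $\tau(x,y):=\sup_{\lambda\in\C_+}\log\|\Phi(y,x;\lambda)\|/\im\lambda$. This is a pseudometric on $\R$. By \eqref{Phi} and (P1),
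\begin{gather}
|z_0(y)-z_0(x)|\le\tau(x,y)\le|y-x|,\label{tau1}\\
R^{-1}\log\|\Phi(y,x;R\zeta)\|\to\tau(x,y)\im\zeta\quad\text{in }L^1_{\rm loc}(\C_+),\quad R\to\infty.\label{tau2}
\end{gather}
The idea of reading off length from such a hyperbolic development is due to Hambly and Lyons \cite{HL}. Statements close to the next lemma, for the signature of a path, are proved in \cite{BG,Med,Sig}.

\begin{lemma}\label{type}
If $z_0$ is reduced, then $\tau(x,y)=|x-y|$ for all $x,y$. Conversely, if there is $h>0$ such that $\tau(x,y)>0$ for $0<|x-y|<h$, then $z_0$ is reduced.
\end{lemma}
\begin{proof}
The number $2\log\|\Phi(y,x;\lambda)\|$ is the distance between the cosets of $\Phi(x,0;\lambda)$ and $\Phi(y,0;\lambda)$ in the hyperbolic space $SU(2)\backslash SL_2(\C)$. It therefore satisfies Gromov's four-point condition with an absolute constant. By \eqref{tau2}, $\tau$ satisfies that condition with constant zero. The metric space $\mathcal T=\R/\{\tau=0\}$ is connected, so it is a real tree \cite[Chapter 2]{Chi}. By \eqref{tau1}, $z_0$ factors through the projection $\R\to\mathcal T$.

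If $z_0$ is reduced, the projection is injective. Arcs in a real tree are geodesics, so $\tau$ is additive along $\R$. Summing the first inequality of \eqref{tau1} over fine partitions gives $\tau(x,y)\ge|x-y|$.

Under the second assumption the projection is locally injective, and a locally injective path in a real tree is injective. On the other hand, all iterated integrals of a tree-like arc of finite length vanish (\cite{HL}, \cite[Theorem 1.1]{BGLY}). For such an arc $\Phi(y,x;\cdot)\equiv I$ and $\tau(x,y)=0$. Hence there is none.
\end{proof}

Our solutions come from a version of the dressing method \cite{ZM}. The proof uses the usual vanishing argument \cite{Zh} and Sym's formula \cite{Sym}. Put $\Theta:=\lambda x+4\lambda^3t$.

\begin{proposition}\label{dress}
Let $V:\C\to SL_2(\C)$ be locally Lipschitz and symmetric. Suppose that
$$W:=e^{-i\Theta\sigma_3}V^{-1}(\dbar V)e^{i\Theta\sigma_3}$$
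decays faster than any power of $N$, locally uniformly in $t>0$ and $x\in\R$. Then there is a unique continuous $M=M(t,x,\lambda)$ with $\dbar M=MW$ and $M\to I$ as $\lambda\to\infty$. It is symmetric. For some $O=O(t,x)\in SO(2)$, the function $F:=OMe^{-i\Theta\sigma_3}V^{-1}$ is entire, symmetric and $SL_2(\C)$-valued, and
\begin{equation}\label{sym}
F=I+\ell\langle z(t,x)\rangle+O(\lambda^2),\qquad\lambda\to0,
\end{equation}
where $z$ is a smooth solution of \eqref{flow} on $(0,\infty)\times\R$.
\end{proposition}
\begin{proof}
The problem is equivalent to $M=I+\mathcal C(MW)$, and $M\mapsto\mathcal C(MW)$ is compact on the continuous matrix functions on the Riemann sphere. The equation $\dbar M=MW$ says that $\tilde F:=Me^{-i\Theta\sigma_3}V^{-1}$ is entire, and we have $\tilde F(\lambda)\tilde F(\bar\lambda)^*=M(\lambda)M(\bar\lambda)^*$. If $M=\mathcal C(MW)$, this product is entire and tends to zero. Then $\tilde F=0$ on $\R$, and so $M=0$. The Fredholm alternative gives a unique solution. It is smooth in $(t,x)$, because differentiation only multiplies the entries of $W$ by polynomials in $\lambda$.

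Liouville's theorem gives $\det M=1$ and $M(\lambda)M(\bar\lambda)^*=I$, and uniqueness gives $M^\sharp=M$. Thus $O:=\tilde F(0)^{-1}\in SO(2)$. The coefficient of $\ell$ in $F$ is real, Hermitian and traceless, so \eqref{sym} defines a smooth function $z$. With $X:=OM\sigma_3M^{-1}O^{-1}$ we have
$$F_xF^{-1}=\ell X+O(1),\qquad F_tF^{-1}=-4\ell^3X+O(1),\qquad\lambda\to\infty.$$
Both functions are therefore polynomials, and they vanish at $\lambda=0$. By \eqref{sym} and the symmetries they have the form \eqref{lax}, with $T=\langle z_x\rangle=O\sigma_3O^{-1}$. In particular $|z_x|=1$. By \eqref{zc}, $\beta=2k$ and $\alpha_2=-k_x$. Finally $-\det\mathcal B=16\ell^6+O(N^3)$, while by \eqref{lax} the coefficient of $\ell^4$ in $-\det\mathcal B$ is $-8\alpha_1-4k^2$. Hence $\alpha_1=-k^2/2$, which is \eqref{flow}.
\end{proof}

To identify the limit as $t\to0$ we need a form of Carleman's formula for several subharmonic functions that nearly agree.

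\begin{lemma}\label{patch}
Let $\{\chi_i\}$ be a finite smooth partition of unity on $\overline{\C_+}$ with $N|\nabla\chi_i|+N^2|\nabla^2\chi_i|\le C_0$, which contains functions $\chi_0$ and $\chi_\infty$ equal to $1$ near $0$ and near $\infty$, respectively. Let $\Lambda_i$ be continuous in a relative neighbourhood of $\supp\chi_i$, subharmonic off $\R$ and zero on $\R$. Suppose that $\Lambda_\infty$ is bounded and $\Lambda_0=d\im\lambda+O(N^2)$ near $0$. Then, for every locally integrable $\Lambda$,
$$d\le C(C_0)\sum_i\int_{\supp\nabla\chi_i}|\Lambda_i-\Lambda|\,N^{-3}\,dA.$$
\end{lemma}
\begin{proof}
The function $\varphi:=\im\lambda/N^2$ is harmonic. Let $\varphi_\eps$ be $\varphi$ multiplied by standard radial cutoffs that remove $N\lesssim\eps$ and $N\gtrsim1/\eps$. Then $\int_{\C_+}\Lambda_i\Delta(\chi_i\varphi_\eps)\ge0$. Indeed, one may cut off the test function at $\im\lambda\asymp\delta$, and the error tends to zero with $\delta$ because both factors vanish on $\R$.

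Sum over $i$ and let $\eps\to0$. By Green's formula the region $N\asymp\eps$ contributes $-\pi d+O(\eps)$, and the region $N\asymp1/\eps$ contributes $O(\eps)$. Since $\sum_i\Delta(\chi_i\varphi)=0$ in $\C_+$, we obtain $\pi d\le\sum_i\int(\Lambda_i-\Lambda)\Delta(\chi_i\varphi)$, which gives the claim.
\end{proof}

\section{Monodromy data of a reduced curve}
In this section $z_0$ is reduced, and we construct a matrix $V$ for Proposition \ref{dress}. We use the sectors
\begin{gather*}
S_+:=\{0\le\arg\lambda\le\pi/3\},\qquad S_-:=\{\pi/3\le\arg\lambda\le\pi/2\},\qquad\Gamma:=S_+\cap S_-,\\
\Omega_m:=\{|\arg\lambda-\pi/3|<m\pi/100\},\qquad\Sigma_+:=\{|\arg\lambda|<2\pi/5\},\qquad\Sigma_-:=i\Sigma_+.
\end{gather*}
Note that $\overline{\Omega_6}\setminus\{0\}\subset\Sigma_+\cap\Sigma_-$. We also put
$$q:=-8\lambda^3,\qquad\text{so that}\qquad e^{2i\Theta}=e^{2i\lambda x-itq}.$$
Then $\im q\le0$ in $S_+$ and $\im q\ge0$ in $S_-$. On $\Omega_6$ the function $q$ is a conformal coordinate which maps $\Gamma$ to the positive axis. Given $x\in\R$ and a vector function carrying the subscript $\pm$, we write
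$$\hat u_\pm:=e^{\mp i\lambda x}\Phi(x,0;\lambda)u_\pm.$$
Until $V$ is defined, all assertions refer to the region $N>N_0$, where $N_0$ is increased finitely many times. Estimates involving hats hold for $N$ large depending on $x$.

\begin{proposition}\label{weyl}
There are powers of two $R_m$, with $R_1\ge e^{10}$ and $R_{m+1}\ge R_m^2$, and holomorphic maps
$$U_+=(w_+,u_+):\Sigma_+\to SL_2(\C),\qquad U_-=(u_-,w_-):\Sigma_-\to SL_2(\C)$$
such that $U_+$ is unitary on the positive axis and $U_-^\sharp=U_-$. Putting $n=n(N):=m$ for $R_m\le N<R_{m+1}$, we have:
\begin{enumerate}
\item[(a)] $\|U_\pm\|\le n^{CN}$;
\item[(b)] $|\hat u_\pm|\le e^{CN/n}$ in $\Sigma_\pm\cap\C_+$, for every $x$;
\item[(c)] the function $a:=\det(u_-,u_+)$ satisfies $|a|\ge e^{-CN/n}$ at some point of $\Omega_1\cap\A_{2^j}$, for every large $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
We truncate the curve at a distance that grows with the frequency. Let $x_0=0$, $x_m=\sum_{j\le m}1/j$ and, on $\Sigma_+$ and $\Sigma_-$ respectively,
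$$\mu_m^+:=\lambda\big(1-e^{-\eps_m\lambda^{6/5}}\big),\qquad\mu_m^-:=\lambda\big(1-e^{-\eps_m(-i\lambda)^{6/5}}\big).$$
Then $|\mu_m^\pm|\le2N$, and $\mu_m^\pm-\lambda$ decays faster than any exponential. Put
$$P_m^\pm:=\Phi(\pm x_m,\pm x_{m-1};\mu_m^\pm)\cdots\Phi(\pm x_1,0;\mu_1^\pm),\qquad L_m^\pm:=\sum_{j\le m}\mu_j^\pm/j.$$
Starting from $R_0=e^{10}$, choose $\eps_m>0$ so small that $|\mu_m^\pm|\le2^{-m}$ for $N\le R_{m-1}$. Then choose $R_m\ge R_{m-1}^2$ so large that
$$\|P_m^\pm\Phi(\pm x_m,0;\lambda)^{-1}\|\le2,\qquad|L_m^\pm-x_m\lambda|\le1\qquad\text{for }N\ge R_m,$$
and that each set $\Omega_1\cap\A_\rho$, $\rho\ge R_m$, contains a point where
\begin{equation}\label{good}
\log\|\Phi(x_m,-x_m;\lambda)\|\ge2x_m\im\lambda-N/m.
\end{equation}
This is possible by \eqref{tau2} and Lemma \ref{type}. It is the only place in the construction where we use that $z_0$ is reduced.

The limits $P^\pm,L^\pm$ as $m\to\infty$ exist locally uniformly. For $R_n\le N<R_{n+1}$, the factor with index $n+1$ has norm at most $e^{2N/n}$, and the product of all later factors has norm at most $e$. The sums $L^\pm$ are estimated in the same way. Hence
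\begin{equation}\label{PQ}
P^\pm=Q^\pm\Phi(\pm x_n,0;\lambda),\qquad\log\|Q^\pm\|+|L^\pm-x_n\lambda|\lesssim N/n.
\end{equation}
Define $U_\pm:=(P^\pm)^{-1}O_\pm e^{\mp iL^\pm\sigma_3}$ with constant $O_\pm\in SO(2)$. The symmetries follow from those of $\Phi$. Properties (a) and (b) follow from \eqref{PQ} and \eqref{Phi}, because $x_n\lesssim\log n$ and $x_n\ge|x|$ for large $N$. Moreover
$$a=e^{i(L^++L^-)}\det\big(Q^+\Phi(x_n,-x_n;\lambda)(Q^-)^{-1}O_-e_1,\,O_+e_2\big),$$
where $e_1,e_2$ is the standard basis. For any matrix $X$, the pairs $(O_+,O_-)$ with $|\det(XO_-e_1,O_+e_2)|<j^{-4}\|X\|$ form a set of measure $O(j^{-2})$. Apply this at a point of $\Omega_1\cap\A_{2^j}$ satisfying \eqref{good} with $m=n(2^j)$. By the Borel--Cantelli lemma, (c) holds for almost every pair.
\end{proof}

The function $n$ tends to infinity very slowly:
\begin{equation}\label{slow}
n(N^2)\le n(N)+1,\qquad n(N')\le n(N)+1+\tfrac1{10}\log(N'/N)\quad\text{for }N'\ge N.
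\end{equation}
In particular $n\lesssim\log\log N$. We put $\eta=\eta(N):=e^{-\sqrt n}$ and call a function $f$
\begin{itemize}
\item \emph{moderate} if $|f|\lesssim n^{CN}$ for some $C$;
\item \emph{negligible} if $|f|\lesssim e^{-cnN}$ for some $c>0$;
\item \emph{small in the mean} on a set $X$ if $\int_{X\cap\A_\rho}|f|\,dA\lesssim\rho^3/n(\rho)$ for large $\rho$.
\end{itemize}
The product of a moderate and a negligible function is negligible. Since $\det U_\pm=1$, the functions $1/|u_\pm|$ are moderate.

\begin{remark}\label{cells}
We apply (P2) to rescaled dyadic annuli, using (b), (c) and $|a|\le|\hat u_+||\hat u_-|$. It follows that $\log|a|$ is small in the mean on $\Omega_6$, that $\log|\hat u_\pm|$ is small in the mean on $S_\pm$, and that
\begin{equation}\label{mass}
\int_{\Omega_6\cap\A_\rho}\big(\Delta\log|a|+\rho^{-1}|\nabla\log|a||\big)\lesssim\rho/n(\rho).
\end{equation}
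Furthermore $|a|\ge e^{-N}$ on $\Omega_6\setminus\mathcal Z$, where $\mathcal Z$ is a union of disks. Only $O(\rho)$ of them meet $\A_\rho$, and their radii have sum $O(\eta(\rho)^3\rho)$.

In the $q$-plane, the unit neighbourhood of these disks has projections of length $O(\eta^3\rho^3)$ on both axes. We can therefore choose successively numbers $q_j=8N_j^3$ and $h_j$, with $N_1$ large, such that
$$\eta_jq_j\le q_{j+1}-q_j\le2\eta_jq_j,\qquad\eta_j^2q_j\le h_j\le2\eta_j^2q_j,$$
and the boundary of the \emph{cell}
$$\Pi_j:=\{\lambda\in\Omega_1:\ q_j\le\re q\le q_{j+1},\ |\im q|\le h_j\}$$
has $q$-distance more than $1$ from $\mathcal Z$. Here $\eta_j=\eta(N_j)$, and likewise $n_j=n(N_j)$. We put
$$D_j:=\{\lambda\in\Omega_1:|q-q_j|\le\eta_j^{1/2}q_j\}\supset\Pi_j,\qquad\Pi:=\bigcup_j\Pi_j,\qquad D:=\bigcup_jD_j.$$
There are $O(1/\eta)$ cells in each dyadic annulus. The set $D\cap\A_\rho$ has area $O(\eta^{1/2}\rho^2)$, so $nN1_D$ is small in the mean. \hfill$\square$
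\end{remark}

We next split $1/a$ into two factors. The zeros of $a$ need not satisfy the Blaschke condition, so we balance them by auxiliary zeros, as in Lindel\"of's theorem on functions of integer order \cite{Lev}. Fix a smooth function $\chi$ of $\arg\lambda$, equal to $1$ for $\arg\lambda\le\pi/3+4\pi/100$ and to $0$ for $\arg\lambda\ge\pi/3+5\pi/100$.

\begin{proposition}\label{scalar}
There are meromorphic functions $\delta_+$ on $\{|\arg\lambda|<\pi/3+4\pi/100\}$ and $\delta_-$ on $\{|\arg\lambda-\pi/2|<\pi/6+4\pi/100\}$ such that:
\begin{enumerate}
\item[(a)] $|\delta_+|=1$ on $\R$, $\delta_-^\sharp=\delta_-$, and $\delta_+\delta_-a=1$ on $\Omega_4$;
\item[(b)] $\log|\delta_\pm|$ are small in the mean;
\item[(c)] the following functions are holomorphic and bounded by $e^{CN}$: $\delta_+$ on $S_+\cup\Pi$; $\delta_-$ on $S_-\setminus\Pi$; $1/\delta_\pm$ on $\Omega_3$; and $\delta_+^{\pm1}$ on $\{|\arg\lambda|\le\pi/12\}$.
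\end{enumerate}
\end{proposition}
\begin{proof}
For large $m$, restrict the measure $-\Delta(\chi\log|a|)$ to $(S_-\setminus\Pi)\cap\A_{2^m}$ and add its mirror image in the imaginary axis. By \eqref{mass} the result has total variation $O(2^m/n(2^m))$. Consider its moment $\int\im\zeta\,|\zeta|^{-2}$. A mass $-2\pi$ at $2^mi$ lowers the moment by $2\pi2^{-m}$. A pair of masses $2\pi$ at $2^me^{i\pi/6}$ and $2^me^{5\pi i/6}$ raises it by the same amount. Adding $O(2^m/n(2^m))$ masses of one of these kinds, we get a measure $\nu_m$ with
$$\|\nu_m\|\lesssim2^m/n(2^m),\qquad\Big|\int\im\zeta\,|\zeta|^{-2}d\nu_m\Big|\lesssim2^{-m}.$$
Put
$$\mathcal P(\lambda):=\frac1{2\pi}\sum_m\int\log\Big|\frac{\lambda-\zeta}{\lambda-\bar\zeta}\Big|\,d\nu_m(\zeta).$$
The kernel is $-2\im\lambda\im\zeta\,|\zeta|^{-2}+O(N^2|\zeta|^{-2})$ for $|\zeta|\ge4N$ and $O(|\zeta|/N)$ for $|\zeta|\le N/4$. For $|\zeta|\asymp\rho$ its absolute value has bounded mean over $\lambda\in\A_\rho$. By \eqref{slow}, the series converges and $\mathcal P$ is small in the mean. Also $\mathcal P(\bar\lambda)=-\mathcal P(\lambda)$, $\mathcal P^\sharp=\mathcal P$, and $\Delta\mathcal P=\sum\nu_m$ in $\C_+$.

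On the two simply connected regions in the statement, the functions
$$\mathcal P\qquad\text{and}\qquad-\mathcal P-\chi\log|a|-(\chi\log|a|)^\sharp$$
have Laplacians that are sums of point masses with weights in $2\pi\mathbb Z$. So they equal $\log|\delta_+|$ and $\log|\delta_-|$ for some meromorphic $\delta_\pm$. We fix the unimodular constants so that (a) holds, and (b) is clear.

In the first quadrant, $\delta_+$ vanishes only on $\arg\lambda=\pi/6$ and has poles only in $S_-\setminus\Pi$. The function $\delta_-$ vanishes only on the imaginary axis and has poles only in $S_+\cup\Pi$. The sub-mean value inequality and (b) give all the bounds in (c) except those for $\delta_\pm$ in $\Omega_2$. On $\Omega_3\setminus\mathcal Z$ we have $|\delta_\pm|=1/|a\delta_\mp|\le e^{CN}$. The components of $\mathcal Z$ do not meet the boundaries of the cells, so the maximum principle gives the remaining bounds.
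\end{proof}

On $\Omega_6$ we write
\begin{equation}\label{r}
u_-=a(w_++ru_+),\qquad r:=\det(w_+,u_-)/a.
\end{equation}
The next proposition removes the poles of $r$ in $\Pi_j$ by a term attached to a time interval $[t_{j+1},t_j]$. The device is akin to the construction of solutions of linear equations supported in a time strip \cite{Jo}.

\begin{proposition}\label{poles}
There are times $t_1>t_2>\dots\to0$ with $t_j\lesssim(\eta_jN_j)^{-2}$, and meromorphic functions $r_j$ on $\Omega_6$ with poles only in the interior of $\Pi_j$, such that $r-r_j$ is holomorphic and moderate on $\Pi_j$, uniformly in $j$. With $m_j:=\max_{t_{j+1}\le\sigma\le t_j}|e^{i\sigma q}|$, we have
\begin{gather}
|r_j|\le n_j^{CN_j}m_j\ \text{ off the interior of }\Pi_j,\qquad|ar_j|\le n_j^{CN_j}m_j\ \text{ on }D_j,\label{rj1}\\
|r_j|\lesssim e^{-n^2N-N_j}m_j\ \text{ off }D_j.\label{rj2}
\end{gather}
\end{proposition}
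\begin{proof}
Let $\omega(y)=\int_0^1e^{i\sigma y}\omega_0(\sigma)\,d\sigma$, where $\omega_0\ge0$ is a Gevrey function of order $3/2$ supported in $[0,1]$, with integral $1$. Then $|\omega(y)|\le Ce^{-|y|^{1/2}}\max(1,|e^{iy}|)$ on $\C$, and $|\omega(y)|\ge1/2$ for $|y|\le1/4$. Put
$$\Delta_j:=(100\eta_jN_j^2)^{-1},\qquad t_j:=\sum_{i\ge j}\Delta_i,\qquad K_j:=\lceil N_j\rceil,$$
$$g_j:=e^{it_{j+1}(q-q_j)}\,\omega\big(\Delta_j(q-q_j)/K_j\big)^{K_j}.$$
Counting cells and using \eqref{slow} gives the bound on $t_j$, and hence $t_jh_j\lesssim N_j$. On $\Pi_j$ the argument of $\omega$ has modulus at most $1/4$. So $|g_j|\ge e^{-CN_j}$ and $|\log m_j|\lesssim N_j$ there. Everywhere,
\begin{equation}\label{gj}
|g_j|\le m_j\exp\Big(CN_j-c\big(|q-q_j|/\eta_jN_j\big)^{1/2}\Big).
\end{equation}

Let $\mathcal R_j(q)$ be the sum of the principal parts of $r/g_j$ at its poles in $\Pi_j$, and define $r_j:=g_j\mathcal R_j$. At the points of $\Pi_j$ within $q$-distance $1$ of its boundary we have $|r/g_j|\le n_j^{CN_j}$. Cauchy's formula then gives $|\mathcal R_j|\le n_j^{CN_j}$ off the interior of $\Pi_j$, which is the first bound in \eqref{rj1}. The function $r-r_j$ is holomorphic on $\Pi_j$, and it is moderate by the maximum principle. Since $ar$ is moderate, the second bound follows.

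Off $D_j$, the square root in \eqref{gj} is at least $c\eta_j^{-1/4}N_j$. If $N\ge2N_j$, it is also at least $cN(N/\eta_jN_j)^{1/2}\gtrsim\eta^{-1/2}N$, by \eqref{slow}. Thus it is at least $c\,\eta(N_*)^{-1/4}N_*$, where $N_*=\max(N,N_j)$. As $\eta^{-1/4}/n^2\to\infty$, we obtain \eqref{rj2}.
\end{proof}

Let $\tilde r:=\sum_jr_j$ and $\tilde S_-:=S_-\cup\{\lambda\in\Omega_1:\im q\ge-1\}$. On $\tilde S_-\cap\Omega_6$ all $m_j$ are bounded by $e^{t_1}$. Hence, on this set,
\begin{equation}\label{rt}
\begin{gathered}
a\tilde r\text{ is holomorphic and moderate},\qquad|\tilde r|\lesssim e^{-n^2N}\text{ off }D,\\
\tilde r\text{ is moderate off }\Pi,\qquad r-\tilde r\text{ is holomorphic and moderate on }\Pi.
\end{gathered}
\end{equation}

The columns of $V$ will be essentially $\delta_-(u_--a\tilde ru_+)$ and $\delta_+u_+$. They need small corrections, because $u_+$ is not defined on all of $S_-$ and because $\delta_\pm$ have zeros. Let
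$$B(\lambda):=\prod_\zeta(1-\lambda^2/\zeta^2)(1-\lambda^2/\bar\zeta^2),$$
where $\zeta$ runs over the zeros of $a$ in $\Omega_2$, with multiplicity. By \eqref{mass}, $|B|\le e^{CN}$ everywhere and $|B|\ge e^{-CN}$ in the first quadrant outside $\Omega_3$. By the sub-mean value inequality, $|B/a|\le e^{CN}$ on $\Omega_1$. On $\Sigma_+$ the function $Q(\lambda):=\sum_{m\ge1}\lambda^2/(\lambda+R_m)$ equals $n\lambda+O(N)$. Put
$$E_+:=B(\lambda)e^{-Q(\lambda)},\qquad E_-:=B(\lambda)e^{-Q(-i\lambda)}.$$
Then $E_+$ is real on $\R$, $E_-^\sharp=E_-$, and
\begin{equation}\label{E}
\begin{gathered}
E_\pm\text{ is negligible on }\Sigma_\pm,\qquad|E_\pm|\ge e^{-CnN}\text{ on }S_\pm\setminus\Omega_3,\\
E_\pm/a\text{ is holomorphic and negligible on }\Omega_1.
\end{gathered}
\end{equation}
Let $f:=\chi a\tilde ru_+$ on $\tilde S_-$, understood as zero where $\chi=0$, and let
$$\xi:=\mathcal C\big(1_{N>N_0}\,\dbar(f+f^\sharp)/E_-\big).$$
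By \eqref{rt} and \eqref{E} the density decays exponentially. So $\xi$ is bounded, and $\xi^\sharp=\xi$. We define
\begin{gather}
(w,v_+):=(1+E_+^2)^{-1/2}\,U_+\begin{pmatrix}\delta_+^{-1}&E_+\\-E_+&\delta_+\end{pmatrix},\label{vplus}\\
v_-:=\delta_-(u_--f-f^\sharp+E_-\xi)+E_-w_-.\label{vminus}
\end{gather}
The matrix $(w,v_+)$ has determinant one and is unitary on $\R$. It is holomorphic and moderate for $|\arg\lambda|\le\pi/12$. The vector $v_-=v_-^\sharp$ is meromorphic on the union of $\tilde S_-$ and its mirror image.

\begin{proposition}\label{vectors}
The vectors $v_\pm$ have the following properties.
\begin{enumerate}
\item[(a)] $v_+$ is holomorphic and moderate on $S_+\cup\Pi$, and so is $v_-$ on $\tilde S_-$.
\item[(b)] The vector $y_+:=v_+/\delta_+$ is holomorphic on $\Omega_1$, where $y_+-u_+$ and $\det(u_-,y_+)/a-1$ are negligible. On $\tilde S_-\cap\Omega_1$,
\begin{gather}
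v_-=\delta_+^{-1}\big(w_++(r-\tilde r)u_++\eps_0\big),\label{v1}\\
v_-=\delta_-(1+\eps_1)y_-,\qquad y_-:=u_--(a\tilde r+\eps_2)y_+,\label{v2}
\end{gather}
where the vector $\eps_0$ and the scalars $\eps_1,\eps_2$ are holomorphic and negligible.
\item[(c)] On $S_\pm$ we have $|v_\pm|\ge e^{-CnN}$, and $\log|\hat v_\pm|$ is small in the mean for every $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{E} and Proposition \ref{scalar}(c), each of the vectors
$$y_+-u_+\ \text{ on }\Omega_1,\qquad v_-/\delta_--(u_--a\tilde ru_+)\ \text{ on }\tilde S_-\cap\Omega_1$$
is $a$ times a holomorphic negligible vector. This gives the claims about $y_+$. With \eqref{r} and $\delta_-a=1/\delta_+$, it also gives \eqref{v1}. By Cramer's rule, $a$ times a holomorphic negligible vector is a combination of $u_-$ and $y_+$ with holomorphic negligible coefficients. Since $a\tilde r$ is moderate, \eqref{v2} follows. Part (a) follows from \eqref{rt} and Proposition \ref{scalar}(c), where for $v_-$ we use \eqref{v1} on $\Pi$ and \eqref{vminus} elsewhere.

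We prove (c) first on $D$. There $v_+=\delta_+y_+$, so $1/|v_+|$ is moderate. On $S_-\cap\Pi$, formula \eqref{v1} shows that $\det(v_-,v_+)-1$ is negligible, so $1/|v_-|$ is moderate. On $S_-\cap D\setminus\Pi$, the vector $u_--a\tilde ru_+$ is the image of $u_-$ under $b\mapsto b-\tilde r\det(b,u_+)u_+$. This map has determinant one and moderate norm, so $1/|v_-|$ is again moderate. Thus $|\log|\hat v_\pm||\lesssim nN$ on $S_\pm\cap D$.

Now consider $S_\pm\setminus D$, and fix $c'>0$ with $|E_\pm|\le e^{-2c'nN}$. Where $|\delta_\pm|\ge e^{-c'nN}$, the vector $v_\pm/\delta_\pm-u_\pm$ is negligible, and hence $|\hat v_\pm|\asymp|\delta_\pm\hat u_\pm|$. Where $|\delta_\pm|<e^{-c'nN}$, we are outside $\Omega_3$. There $|f|\le|E_-|$ on $S_-$, and \eqref{vplus}, \eqref{vminus} give $|\det(u_\pm,v_\pm)|\ge|E_\pm|/2$. Hence $|v_\pm|\ge e^{-CnN}$ and $|\log|\hat v_\pm||\lesssim nN\lesssim|\log|\delta_\pm||$. In all cases the lower bound in (c) holds, and
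$$|\log|\hat v_\pm||\lesssim1+|\log|\delta_\pm||+|\log|\hat u_\pm||+nN1_D.$$
The right-hand side is small in the mean.
\end{proof}

\begin{proposition}\label{data}
There is a locally Lipschitz symmetric map $V:\C\to SL_2(\C)$ such that, for large $N$, its second column is $v_+$ on $S_+$, its first column is $(1+o(1))v_-$ with a scalar factor on $S_-$, and
\begin{equation}\label{W}
\|V\|\le e^{CnN},\qquad\|W\|\lesssim e^{2|x|N}\big(e^{-cnN}+e^{CnN-ct\eta^3N^3}\big)
\end{equation}
for all $t>0$ and $x\in\R$.
\end{proposition}
\begin{proof}
Let $h\asymp\eta^3N^3$ be a smooth function of $N$ with $|h'|\lesssim h/N$, and put $X_\theta:=\{\lambda\in\Omega_1:|\im q|\le\theta h\}$. Then $X_1\subset\Pi$ for large $N$. All cutoffs below have polynomially bounded gradients. \\[5pt]
{\bf Step 1.} We extend $v_-$ across $\Gamma$. Let $\kappa_j$ be a cutoff equal to $1$ on $D_j$ and supported in $\{N_j/2\le N\le2N_j\}$. Put
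$$v':=\delta_+^{-1}\Big(w_++\big(r-\sum_j\kappa_jr_j\big)u_+\Big)\quad\text{on }X_1.$$
On $X_1\cap\supp\kappa_j$ we have $m_j\le e^{t_jh}\le e^{CN}$. By Proposition \ref{poles}, $v'$ is smooth and moderate, and $\dbar v'$ is negligible. By \eqref{v1} and \eqref{rj2}, $v'-v_-$ is negligible on $X_1\cap\tilde S_-$.

Let $\vartheta$ be a smooth function of $\im q$, equal to $1$ for $\im q\ge0$ and to $0$ for $\im q\le-1/2$. Put $v'':=\vartheta v_-+(1-\vartheta)v'$ on $S_-\cup X_1$, and $d:=\det(v'',v_+)$ on $X_1$. Then $\dbar v''$, $d-1$ and $\dbar d$ are negligible. Finally let $v:=d^{-\kappa}v''$, where $\kappa$ is a cutoff equal to $1$ on $X_{1/2}$ and supported in $X_1$. Then $\det(v,v_+)=1$ on $X_{1/2}$ and $\dbar v$ is negligible. On $S_-$, the vector $\dbar v$ is a negligible scalar multiple of $v$. \\[5pt]
{\bf Step 2.} Put $V:=(b,v_+)$ on $S_+$ and $V:=(v,b)$ on $S_-$, where $b$ is chosen so that $\det V=1$. This condition is affine in $b$, so choices can be glued by cutoffs. We take $V=(v,v_+)$ on $X_{1/4}$ and $V=(w,v_+)$ for $\arg\lambda\le\pi/24$. Outside $X_{1/2}\cup\{\arg\lambda\le\pi/12\}$ we take $b$ orthogonal to the other column. Proposition \ref{vectors} and Cauchy's estimates on disks of radius $cN^{-2}$ give $\|V\|+\|\dbar V\|\le e^{CnN}$.

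The traceless matrix $V^{-1}\dbar V$ is negligible where $|\im q|\le h/4$. It is strictly lower triangular on $S_+$. On $S_-$ it is upper triangular with negligible diagonal. In $W$ the lower entry is multiplied by $e^{2i\Theta}$ and the upper one by $e^{-2i\Theta}$. On the relevant sector each factor is at most $e^{2|x|N-t|\im q|}$. This proves \eqref{W} in the first quadrant. \\[5pt]
{\bf Step 3.} The matrix $V$ lies in $SU(2)$ on the real axis and in $SL_2(\R)$ on the imaginary axis. These groups are connected and $SL_2(\C)$ is simply connected. Hence $V$ has a Lipschitz extension to the remaining quarter disk with the same property and with $V(0)=I$. We extend it to $\C$ by the two symmetries. Then
\begin{equation}\label{Wsym}
W^\sharp=-W,\qquad W(\bar\lambda)^*=-W(\lambda),
\end{equation}
so \eqref{W} holds in all quadrants.
\end{proof}

\section{Transport of eigenfunctions near the singular time}
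In this section $z$ is an arbitrary smooth solution of \eqref{flow} on $(0,t_0)\times\R$ which develops $z_0$. We denote by $\Phi_t$ the transfer matrix of $z(t,\cdot)$. By \eqref{develop}, $\Phi_t\to\Phi$ as $t\to0$ for each fixed $\lambda$.

\begin{proposition}\label{transport}
Let $\zeta\in\C_+$ and $\mathsf c=\mathsf c(\zeta):=4\im\zeta^3/\im\zeta$. For all $x,y\in\R$,
$$\log\|\Phi_{R^{-2}}(y,x;R\zeta)\|-\log\|\Phi(y+\mathsf c,x+\mathsf c;R\zeta)\|=o(R),\qquad R\to\infty.$$
\end{proposition}
\begin{proof}
Let $\psi$ be any nonzero vector solution of the Lax pair with $\lambda=R\zeta$. Put
$$g:=\log|\psi|,\qquad\mathsf P:=\psi\psi^*/|\psi|^2,\qquad\gamma:=\tr(T\mathsf P)\in[-1,1].$$
Then
\begin{gather*}
g_x=\gamma\im\lambda,\qquad g_t=\im\lambda\,\tr(\langle z_t\rangle\mathsf P)+2k\re(\ell^2\tr(J\mathsf P))+4\gamma\im\lambda^3,\\
\mathsf P_x=\ell T\mathsf P+\bar\ell\,\mathsf PT-2\gamma\im\lambda\,\mathsf P.
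\end{gather*}
The last expression is real-linear in $z_x$. It vanishes when $\mathsf P$ is a spectral projection of $T$, so $\|\mathsf P_x\|\lesssim R\sqrt{1-\gamma^2}$. All estimates below are uniform in $\psi$ and in $0<t\le R^{-2}$. \\[5pt]
{\bf Step 1.} We have $\tr(T\mathsf P_x)=2(1-\gamma^2)\im\lambda$. Let $I$ be a bounded interval and $T_*(x)$ a smooth matrix function. Integrating $\tr(T_*\mathsf P_x)$ by parts gives
$$\int_I(1-\gamma^2)\,dx\le C\|T(t)-T_*\|_{L^1(I)}+C(T_*)/R.$$
Taking $T_*$ close to $\langle z_0'\rangle$ and using \eqref{develop}, we conclude that
\begin{equation}\label{Px}
\int_I\|\mathsf P_x\|\,dx=o(R).
\end{equation}
{\bf Step 2.} Let $x_*$ be a Lebesgue point of $z_0'$, let $e:=z_0'(x_*)$, and put $X:=\re(\bar e(z-z_0(x_*)))$ and $I:=[x_*-2h,x_*+2h]$. Let $\varphi$ be smooth and supported in $[-h,h]$, with $0\le\varphi\le1/h$ and $\int\varphi=1$. If $h$ is small, and then $t$ is small, $X<-h$ at the left end of $I$ and $X>h$ at the right end. Thus the weight $\varpi:=\varphi(X)X_x$ satisfies
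\begin{equation}\label{weight}
\int_I\varpi\,dx=1,\qquad|\varpi|\le1/h,
\end{equation}
and no boundary terms arise below. Since $\varpi_t=(\varphi(X)X_t)_x$,
$$\frac d{dt}\int_Ig\varpi\,dx=\int_I\varphi(X)(g_tX_x-g_xX_t)\,dx.$$
The tangential part $-k^2z_x/2$ of $z_t$ cancels, and
$$g_tX_x-g_xX_t=-k_x\im\lambda\,\tr(\langle ie\rangle\mathsf P)+2kX_x\re(\ell^2\tr(J\mathsf P))+4\gamma X_x\im\lambda^3.$$
Integrate the term with $k_x$ by parts and insert the formula for $\mathsf P_x$. The first two terms then contribute $\int_I\mathcal L(X,\mathsf P)[kz_x]\,dx$. Here $\mathcal L(X,\mathsf P)$ is a real-linear form on $\C$ which vanishes for $|X|\ge h$ and is $O_h(R^2)$ together with its derivatives in $X$ and $\mathsf P$. Since $kz_x=-iz_{xx}$, we can integrate by parts again. By \eqref{Px} the contribution is $o(R^3)$, for fixed $h$. Therefore the functions $f_R(s,x):=R^{-1}g(sR^{-2},x)$, $0<s\le1$, satisfy
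\begin{equation}\label{weak}
|\partial_xf_R|\le\im\zeta,\qquad\frac d{ds}\int_If_R\varpi\,dx=\mathsf c\int_I(\partial_xf_R)\varpi\,dx+o(1).
\end{equation}
{\bf Step 3.} Normalize $f_R(1,0)=0$. By \eqref{weight} and \eqref{weak},
$$|f_R(s,x_*)-f_R(s',x_*)|\le C|s-s'|+Ch+o(1),$$
with $C$ depending only on $\zeta$. Lebesgue points are dense and $h$ is arbitrarily small. Hence every sequence of such functions with $R\to\infty$ has a subsequence converging to a Lipschitz function $f$, uniformly for $0<s\le1$ and bounded $x$.

By \eqref{develop}, the weights $\varpi$ converge in $L^1(I)$, uniformly in $s$, to a weight independent of $s$. So we can integrate \eqref{weak} in $s$ and pass to the limit. Letting $h\to0$ and using \eqref{weight}, we get
$$f(s,x_*)-f(s',x_*)=\mathsf c\int_{s'}^sf_x(\sigma,x_*)\,d\sigma$$
for almost every $x_*$. Thus $f$ is a function of $x+\mathsf cs$. As this holds for every subsequential limit,
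$$f_R(1,y)-f_R(1,x)=f_R\big(s,y+\mathsf c(1-s)\big)-f_R\big(s,x+\mathsf c(1-s)\big)+o(1),$$
uniformly in $s$ and $\psi$. The supremum over $\psi$ turns both sides into logarithms of norms of transfer matrices, divided by $R$. Letting $s\to0$ with $R$ fixed completes the proof.
\end{proof}

\section{Proof of the main results}
\noindent{\em Proof of Theorem \ref{main}.} The implication (ii)$\Rightarrow$(iii) is trivial. We prove (i)$\Rightarrow$(ii) in Steps 1--4 and (iii)$\Rightarrow$(i) in Step 5.

Let $z_0$ be reduced. After a translation, $z_0(0)=0$. Since $\eta^3N^2/n\to\infty$, estimate \eqref{W} shows that the matrix $V$ of Proposition \ref{data} satisfies the hypothesis of Proposition \ref{dress}. Let $M$, $F$ and $z$ be the resulting functions. The curves $z(t,\cdot)$ and $z_0$ have unit speed, so it suffices to prove that $z(t,x)\to z_0(x)$ for each fixed $x$. Constants below may depend on $x$ but not on $t$, which is small. \\[5pt]
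{\bf Step 1.} The matrix $G:=F(t,x,\lambda)\Phi(x,0;\lambda)^{-1}$ is entire and symmetric. By \eqref{Phi} and \eqref{sym},
$$\Lambda_0:=\log\|G\|=|z(t,x)-z_0(x)|\im\lambda+O(N^2)\qquad\text{as }\lambda\to0\text{ in }\C_+.$$
We shall apply Lemma \ref{patch}. Let $n_t,\eta_t$ be the values of $n,\eta$ at $N=t^{-1/2}$, and put
$$\rho_1:=\eta_t\,t^{-1/2},\qquad\rho_2:=\eta_t^{-3}t^{-1/2}.$$
By \eqref{slow}, the region $\rho_1\le N\le4\rho_2$ is covered by $O(\sqrt{n_t})$ dyadic annuli, on which $|n-n_t|\le1$. Also by \eqref{slow},
\begin{equation}\label{outer}
t\eta^4N^2\ge e^{-4}\eta_t^4(t^{1/2}N)^{8/5}\ge1\qquad\text{for }N\ge\rho_2.
\end{equation}
Let $\chi_0$ and $\chi_\infty$ be radial cutoffs varying in $\A_{\rho_1}$ and $\A_{2\rho_2}$, respectively. Using fixed angular cutoffs, split $1-\chi_0-\chi_\infty$ into $\chi_+$, $\chi_\Gamma$, their mirror images, and $\chi_-=\chi_-^\sharp$. Here $\chi_+$, $\chi_\Gamma$ and $\chi_-$ are supported in $S_+\setminus\Gamma$, in $\Omega_1$ and in $\{|\arg\lambda-\pi/2|<\pi/6\}$, respectively. All functions below are extended by reflection in the imaginary axis, so it is enough to estimate them in the first quadrant.

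Let $s:=4t|\im\lambda^3|$. Our comparison function is
$$\Lambda:=\log\max\big(e^s|G\hat v_\pm|/|\hat v_\pm|,\ e^{-s}\|G\|\big)\qquad\text{on }S_\pm.$$
If $b$ is parallel to $\hat v_\pm$ and $b'$ is any vector, then on $S_\pm$
\begin{equation}\label{compare}
\begin{aligned}
&\big|\log\max(e^s|Gb|,e^{-s}|Gb'|)-\Lambda\big|\\
&\qquad\lesssim1+|\log|b||+|\log|\det(b,b')||+\log^+(e^{-2s}|b'|).
\end{aligned}
\end{equation}
Indeed, take an orthonormal basis $b_1,b_2$ with $b=|b|b_1$. Then $\Lambda$ is within $O(1)$ of $\log\|(e^sGb_1,e^{-s}Gb_2)\|$. The matrix $(e^sGb,e^{-s}Gb')$ is this one multiplied by a triangular matrix. Its diagonal entries have moduli $|b|$ and $|\det(b,b')|/|b|$, and its remaining entry is at most $e^{-2s}|b'|$ in modulus. \\[5pt]
{\bf Step 2.} We treat all the pieces except $\chi_\Gamma$. On $\A_{\rho_1}$ we have $|\Lambda_0-\Lambda|\le s\lesssim\eta_t^2N$, which is small in the mean. Next put
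$$\Lambda_\pm:=\log\max\big(e^s|G\hat v_\pm|,\ e^{-s}\|G\|\big).$$
These functions are subharmonic near $\supp\chi_\pm$, where $s$ is harmonic, and $\Lambda_+=0$ on $\R$. Moreover $|\Lambda_\pm-\Lambda|\le|\log|\hat v_\pm||$, which is small in the mean by Proposition \ref{vectors}(c).

By \eqref{W} and \eqref{outer}, $\|W\|\le e^{-N}$ for $N\ge\rho_2$. The Neumann series gives a solution of $M_\infty=I+\mathcal C(M_\infty W1_{N>\rho_2})$ with $\|M_\infty-I\|\le1/2$. By \eqref{Wsym} and Liouville's theorem, $M_\infty$ is symmetric and has determinant one. The matrix $MM_\infty^{-1}$ is holomorphic for $N>\rho_2$, so
$$\Lambda_\infty:=\log\|MM_\infty^{-1}\|=\log\|FVe^{i\Theta\sigma_3}\|+O(1)$$
is subharmonic and bounded there, and vanishes on $\R$. Apply \eqref{compare} to the columns of $\Phi(x,0;\lambda)Ve^{i\lambda x\sigma_3}$. This gives
$$|\Lambda_\infty-\Lambda|\lesssim1+|\log|\hat v_\pm||+(CnN-t|\im q|)_+.$$
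By \eqref{outer} the last term vanishes where $|\im q|\ge\eta^3N^3$. The rest of $\A_{2\rho_2}$ has relative area $O(\eta^3)$. So $\Lambda_\infty-\Lambda$ is small in the mean there, uniformly in $t$. \\[5pt]
{\bf Step 3.} We construct $\Lambda_\Gamma$ on $\Omega_1\cap\{N>\rho_1/2\}$. Let $p$ be the index of the active cell, defined by $t_{p+1}\le t<t_p$. Then $p\to\infty$ as $t\to0$. By the definition of $m_j$,
\begin{equation}\label{timing}
m_j|e^{-itq}|\le1\quad\text{on }S_+\text{ if }j>p,\qquad\text{and on }S_-\text{ if }j<p.
\end{equation}
To damp the term with $j=p$, put
$$\mathfrak b:=\Big(\frac{q-q_p}{q+q_p}\Big)^K,\qquad K:=\Big\lceil C_1N_p\frac{\log n_p}{\sqrt{n_p}}\Big\rceil.$$
Then $|\mathfrak b|\le1$ on $\Omega_1$ and $|\mathfrak b|\le\eta_p^{K/2}\le n_p^{-C_1N_p/2}$ on $D_p$. Fix $C_1$ large. By \eqref{rj1} and \eqref{rj2}, the function
$$g:=\mathfrak b\,(ar_p+\eps_2)e^{2i\Theta}$$
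satisfies $|g|\le e^{-N}$ in the layer $-1\le\im q\le0$, $N>\rho_1/2$. Here $\eps_2$ is the negligible function in \eqref{v2}. Let $\vartheta$ be the cutoff from the proof of Proposition \ref{data}, and let $H_0$ be the Cauchy transform of $g\,\dbar\vartheta$ restricted to this layer. Then $|H_0|\lesssim1$, and
$$H:=\mathfrak b\sum_{j>p}ar_je^{2i\Theta}+\vartheta g-H_0$$
is holomorphic on $\Omega_1\cap\{N>\rho_1/2\}$. We define
$$Y_+:=e^{-i\Theta}Fy_+,\qquad Y_-:=\mathfrak be^{i\Theta}Fu_--HY_+,\qquad\Lambda_\Gamma:=\log\max(|Y_+|,|Y_-|).$$
The function $\Lambda_\Gamma$ is continuous and subharmonic. On $S_-$, formula \eqref{v2} gives
$$Y_-=\mathfrak be^{i\Theta}Fy_--H'Y_+,\qquad H':=-\mathfrak b\sum_{j<p}ar_je^{2i\Theta}-H_0.$$
By \eqref{timing}, \eqref{rj1} and \eqref{rj2}, both $\log(1+|H|)$ on $S_+$ and $\log(1+|H'|)$ on $S_-$ are $O(1+nN1_D)$. Up to this error, we may drop the multiple of $Y_+$ from $Y_-$ in computing $\Lambda_\Gamma$.

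We now use \eqref{compare} with $(b,b')=(\hat y_+,\mathfrak b\hat u_-)$ on $S_+$ and with $(b,b')=(\mathfrak b\hat y_-,\hat y_+)$ on $S_-$. In both cases $b$ is parallel to $\hat v_\pm$, $|\det(b,b')|\asymp|\mathfrak ba|$ and $|b'|\lesssim e^{CN/n}$, by Propositions \ref{weyl}(b) and \ref{vectors}(b). Hence, on $S_\pm\cap\Omega_1$,
$$|\Lambda_\Gamma-\Lambda|\lesssim N/n+nN1_D+|\log|a||+|\log|\delta_\pm||+|\log|\hat v_\pm||+\log(1/|\mathfrak b|).$$
Every term except the last is independent of $t$ and small in the mean. For the last, rescaling $\lambda$ by $N_p$ gives
$$\int_{\Omega_1}\log(1/|\mathfrak b|)\,N^{-3}dA=CK/N_p.$$
The integral converges at the origin because $\log(1/|\mathfrak b|)\lesssim K(N/N_p)^3$ there. \\[5pt]
{\bf Step 4.} A function that is small in the mean contributes $O(1/n_t)$ per dyadic annulus to the integrals in Lemma \ref{patch}, and there are $O(\sqrt{n_t})$ annuli. Therefore
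$$|z(t,x)-z_0(x)|\lesssim\frac1{\sqrt{n_t}}+\frac{\log n_p}{\sqrt{n_p}}\longrightarrow0,\qquad t\to0^+.$$
This proves (ii). \\[5pt]
{\bf Step 5.} Assume (iii) and fix $x,y$. The functions $R^{-1}\log\|\Phi_{R^{-2}}(y,x;R\zeta)\|$ are subharmonic in $\zeta\in\C_+$ and lie between $0$ and $|y-x|\im\zeta$. The functions in \eqref{tau2} are Lipschitz in the two endpoints, uniformly in $R$ and locally uniformly in $\zeta$. So \eqref{tau2} remains valid when the endpoints depend continuously on $\zeta$. With Proposition \ref{transport} and dominated convergence, we find that our subharmonic functions converge in $L^1_{\rm loc}$ to
$$\im\zeta\cdot\theta(\mathsf c(\zeta)),\qquad\text{where }\theta(u):=\tau(x+u,y+u).$$
The limit has nonnegative Laplacian. Since $\im\zeta$ and $\mathsf c\im\zeta=4\im\zeta^3$ are harmonic,
$$\Delta\big(\im\zeta\cdot\theta\circ\mathsf c\big)=\im\zeta\,|\nabla\mathsf c|^2\,\theta''\circ\mathsf c$$
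in the sense of distributions. The function $\mathsf c=12(\re\zeta)^2-4(\im\zeta)^2$ is a submersion of $\C_+$ onto $\R$. Hence $\theta$ is convex on $\R$. It is bounded by \eqref{tau1}, so it is constant.

Thus $\tau$ is invariant under translations. Let $x_*$ be a point where $z_0$ is differentiable with $|z_0'(x_*)|=1$. For all sufficiently small $h>0$ and all $x$,
$$\tau(x,x+h)=\tau(x_*,x_*+h)\ge|z_0(x_*+h)-z_0(x_*)|>0.$$
By Lemma \ref{type}, $z_0$ is reduced. \hfill$\square$ \\

\noindent{\em Proof of Corollary \ref{cor}.} A real tree contains no locally injective closed path, so $z_0$ and $x\mapsto z_0(-x)$ are reduced. Let $z^+$ and $z^-$ be solutions on $(0,\infty)\times\R$ that develop these two curves. Define $z(t,x):=z^+(t,x)$ for $t>0$, $z(t,x):=z^-(-t,-x)$ for $t<0$, and $z(0,\cdot):=z_0$. This map is continuous and solves \eqref{flow} for $t\ne0$. The integral $\int_I|k|\,dx$ is the total variation of $z_x(t,\cdot)$ on $I$. The last assertion follows from \eqref{develop} and the lower semicontinuity of the variation under $L^1$ convergence. \hfill$\square$

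\end{document}
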